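\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\spin}{\mathfrak{spin}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\title{\scshape Spinorial Geometry and the Supersymmetry Gap\\ in Eleven Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Backgrounds of $D=11$ supergravity with more than $26$ Killing spinors are considered, with no assumption on the form of the metric or the flux. We prove that they are all maximally supersymmetric. A plane wave with exactly $26$ Killing spinors is known, so the bound is sharp and the supersymmetry gap problem of this theory is solved. The best previous general result required $30$ Killing spinors.

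The proof restricts the Killing spinor equations to an arbitrary null geodesic. There they become algebraic conditions on a subspace, of dimension at least eleven, of the spinor module of $Spin(9)$. These conditions are solved using triality and the action of the Killing superalgebra. Varying the geodesic then shows that the supercovariant curvature vanishes.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

The supersymmetric solutions of $D=11$ supergravity may be organised by the number $N_s\le 32$ of their Killing spinors. For small $N_s$, the Killing spinor equations have been solved using $G$-structures \cite{GP} and spinorial geometry \cite{GGP04}. Gillard's thesis \cite{Gil} develops the second method and applies it to certain configurations with $N_s\le4$. It proposes a classification for every $N_s$, and observes that the method loses its simplifying power once the spinors have trivial common stabiliser.

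At the opposite extreme, Figueroa-O'Farrill and Papadopoulos \cite{FP} classified the backgrounds with $N_s=32$. Gran, Gutowski, Papadopoulos and Roest \cite{N31} showed that $31$ Killing spinors imply maximal supersymmetry locally, and quotients with $N_s=31$ were excluded in \cite{FG}. Gran, Gutowski and Papadopoulos \cite{N30} then excluded $N_s=30$. The proofs in \cite{N31,N30} bring the spinors normal to the Killing spinors into a canonical form, which becomes very difficult for three or more normals.

The largest known value below $32$ is $N_s=26$, attained by a plane wave of Michelson \cite{Mi}. He also excluded $N_s=28$ and $30$, by a computer-aided analysis, for plane waves with constant profile whose flux lies in one of two explicit families. Determining the largest value below $32$ for arbitrary backgrounds is known as the \emph{supersymmetry gap problem}, and the cases $N_s=27,28,29$ have remained open.

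A second approach uses the Killing superalgebra \cite{FMP,FH,FS,Sa}. In this way Di Bella, de Graaf and Santi \cite{BGS} recently proved that $N_s>26$ implies local maximal supersymmetry, provided that the four-form has rank at most $6$ and Euclidean support.

\subsection{Outline of Research}

By a \emph{background} we mean a solution $(M,g,F)$ of the bosonic field equations and the Bianchi identity, with $M$ connected, oriented, time-oriented and spin. Our result is the following.

\begin{thm}\label{main}
A $D=11$ background with $N_s\ge27$ has vanishing supercovariant curvature. It is therefore locally isometric to Minkowski space, $AdS_4\times S^7$, $AdS_7\times S^4$ or the Kowalski-Glikman plane wave. Moreover, $N_s=32$.
\end{thm}

Together with \cite{Mi}, this shows that the largest value of $N_s$ below $32$ is exactly $26$.

We never seek a canonical form for the whole space of Killing spinors. Instead we fix a null vector $k$ and keep only the Killing spinors which it annihilates. These form a subspace $W\subset\bR^{16}$ with $\dim W\ge N_s-16$, and the relevant gauge group is the compact group $Spin(9)$. If $\dim W\ge 11$, then $W$ contains three spinors of each chirality for \emph{every} $Spin(8)\subset Spin(9)$. This is enough to solve the equations.

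The restriction to a null geodesic is an infinitesimal version of the Penrose limit, which cannot decrease $N_s$ \cite{BFP}. Accordingly, the operator $X_w$ below is the integrability operator for plane waves \cite{CLP,GH}, including the time dependence studied in \cite{BMO}. The Lie algebra $\fh$ of section \ref{sec:const} is the analogue, along a geodesic, of the algebra which Figueroa-O'Farrill and Santi attach to the Dirac kernel \cite{FS}. The new steps are the solution of the resulting equations without an ansatz, and the passage back to a general spacetime.

Section \ref{sec:found} collects the material that we need. The conditions on $W$ are derived in section \ref{sec:kse} and solved in section \ref{sec:solve}. Section \ref{sec:geom} proves the local part of Theorem \ref{main}. Appendix \ref{app:tri} contains a lemma on triality, and Appendix \ref{app:quot} proves the final assertion of the theorem.

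\section{Foundational Material}\label{sec:found}

\subsection{$D=11$ Supergravity}

The metric is mostly plus, and $X\cdot X=g(X,X)$ in the Clifford algebra. Vectors and forms are identified, and act on the Majorana spinors $S\cong\bR^{32}$ by Clifford multiplication. The supercovariant derivative of \cite{Gil} can be written as
\begin{equation}
\cD_X=\nabla_X+\Sigma_X\,,\qquad \Sigma_X=\tfrac1{24}\,(X\cdot F-3F\cdot X)\,.
\end{equation}
Let $\varrho$ be the spin representation, so that $[\varrho(G),X]=GX$ for a skew endomorphism $G$. With $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, the curvature of $\cD$ is
\begin{equation}\label{curv}
\cR(X,Y)=\varrho(R(X,Y))+(\nabla_X\Sigma)_Y-(\nabla_Y\Sigma)_X+[\Sigma_X,\Sigma_Y]\,.
\end{equation}
The values of the Killing spinors at a point form a subspace $S'\subset S$ of dimension $N_s$, which is annihilated by $\cR$.

The invariant symplectic form $\fB$ on $S$ obeys $\fB(X\epsilon,\epsilon')=-\fB(\epsilon,X\epsilon')$. It defines a symmetric vector bilinear $\kappa$ by $g(\kappa(\epsilon,\epsilon'),X)=\fB(\epsilon,X\epsilon')$. We use the following known facts.
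\begin{itemize}
\item[(S1)] For null $k$, the Einstein equation gives $\mathrm{Ric}(k,k)=\frac12|\iota_kF|^2$.
\item[(S2)] The field equations and Bianchi identity imply $\Gamma^N\cR_{MN}=0$ \cite{GP}.
\item[(S3)] If $\epsilon$ is a Killing spinor, then $\xi=\kappa(\epsilon,\epsilon)$ is a Killing vector and $\mathcal L_\xi F=0$ \cite{GP}. If $\epsilon'$ is also a Killing spinor, then so is $\mathcal L_\xi\epsilon'=\nabla_\xi\epsilon'-\varrho(\nabla\xi)\epsilon'$ \cite{FMP}. Here $\nabla\xi$ is the endomorphism $X\mapsto\nabla_X\xi$.
\item[(S4)] If $\cR=0$, then the background is locally one of the four symmetric spaces listed in Theorem \ref{main}, with its standard parallel flux \cite{FP}.
\end{itemize}

\subsection{Spinors of $Spin(9)$}\label{sec:spin9}

Let $\Delta=\bR^{16}$, with symmetric gamma matrices $\gamma_1,\dots,\gamma_9$ whose product is $\pm1$. Write $\gamma_w=w^i\gamma_i$. On $\mathrm{End}\,\Delta$ we use the inner product $(a,b)=\tr(a^Tb)$, with norm $\|\cdot\|$. We recall some standard facts \cite{Ha}. The forms of degrees $0,\dots,4$ give an orthogonal decomposition of $\mathrm{End}\,\Delta$, and a form of degree $9-s$ acts as one of degree $s$. The skew matrices are $\Lambda^2\oplus\Lambda^3$, where $\Lambda^2=\spin(9)$. The group $Spin(9)$ is transitive on the unit sphere of $\Delta$.

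A unit vector $v\in\bR^9$ splits $\Delta$ into the eight-dimensional eigenspaces $\Delta_\pm(v)$ of $\gamma_v$. These are the half-spin modules of $\spin(v^\perp)\cong\spin(8)$. By transitivity, every spinor lies in some $\Delta_+(v)$. For a unit spinor $\chi$, the map $w\mapsto\gamma_w\chi$ is an isometric embedding of $\bR^9$. If $\chi\in\Delta_+(v)$, it takes $v^\perp$ onto $\Delta_-(v)$. For spinors $a,b$ we put $(a\wedge b)\chi=a\ip b\chi-b\ip a\chi$.

\begin{lem}\label{rank}
\begin{enumerate}
\item A non-zero two-form has rank at least $8$ on $\Delta$. If its rank is $8$, it equals $x(\gamma_{12}+\gamma_{34})$ in some orthonormal frame. Its kernel is then $\{\chi:\gamma_{1234}\chi=\chi\}$, and its other eigenvalues are $\pm2ix$.
\item A non-zero three-form has rank at least $4$ on $\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
A two-form is conjugate to $x_1\gamma_{12}+x_2\gamma_{34}+x_3\gamma_{56}+x_4\gamma_{78}$, whose sixteen eigenvalues are $i(\pm x_1\pm x_2\pm x_3\pm x_4)$. Suppose that $x_1\ne0$. Two eigenvalues differing only in the sign of $x_1$ cannot both vanish, so the rank is at least $8$. Equality requires $(\pm x_2\pm x_3\pm x_4)^2=x_1^2$ for all signs. Then one of $x_2,x_3,x_4$ equals $\pm x_1$ and the others vanish.

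A skew matrix of rank $2$ has the form $a\wedge b$, with $a,b$ non-zero and orthogonal. If it were a three-form, it would be orthogonal to $\spin(9)$. Then $a$ would be orthogonal to $\spin(9)\,b=b^\perp$, which is false.
\end{proof}

The next lemma is proved in Appendix \ref{app:tri}.

\begin{lem}\label{tri}
Let $W\subset\Delta$ have dimension at least $11$. Let $C:W\to\Delta$ be a linear map such that
\begin{equation}\label{Csym}
\ip{\gamma_w\chi}{C\eta}=\ip{\gamma_w\eta}{C\chi}\qquad\text{for all }\chi,\eta\in W,\ w\in\bR^9\,.
\end{equation}
Then $C$ is a real multiple of the inclusion.
\end{lem}

\section{The Killing Spinor Equations along a Null Geodesic}\label{sec:kse}

\subsection{The Supercovariant Curvature}

Fix a point of $M$ and a null vector $k\neq0$ there. Complete it to a frame $k,l,e_1,\dots,e_9$, where $l$ is null, $g(k,l)=1$, and the $e_i$ are orthonormal and orthogonal to $k$ and $l$. Parallel transport this frame along the geodesic with initial velocity $k$. A dot will denote differentiation along the geodesic.

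Let $S_k=\ker k=\mathrm{im}\,k\subset S$. This is a Lagrangian subspace for $\fB$. It is preserved by the $e_i$, so we identify it with $\Delta$, with $e_i$ acting as $\gamma_i$. The form $\ip\chi\eta=\fB(\chi,l\eta)$ on $S_k$ is symmetric, non-zero and $Spin(9)$-invariant, hence definite. We choose the sign of $\fB$ to make it positive. Since $\chi=\frac12kl\chi$ on $S_k$, we have
\begin{equation}\label{pair}
\fB(\chi,\epsilon)=\tfrac12\ip\chi{k\epsilon}\,,\qquad \kappa(\chi,\eta)=\ip\chi\eta\,k\,,\qquad \chi,\eta\in S_k\,,\ \epsilon\in S\,.
\end{equation}

Define a three-form $\theta$ and a symmetric endomorphism $A$ on $\bR^9=\mathrm{span}(e_i)$ by
\begin{equation}
\theta_{abc}=-\tfrac1{12}F(k,e_a,e_b,e_c)\,,\qquad A_{ab}=g(R(e_a,k)k,e_b)\,.
\end{equation}
We have $kF=Fk+2\iota_kF$, and $\iota_kF=-12\theta+k\wedge\beta$ for a two-form $\beta$ on $\bR^9$. Therefore $kF\chi=-24\,\theta\chi$ for $\chi\in S_k$. For $w\in\bR^9$, $\chi\in S_k$ and $\epsilon\in S$ it follows that
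\begin{equation}\label{Sig}
\Sigma_k\chi=-\theta\chi\,,\qquad k\Sigma_k\epsilon=3\theta\,k\epsilon\,,\qquad k\Sigma_w\chi=Y_w\chi\,,
\end{equation}
where $Y_w=\gamma_w\theta+3\theta\gamma_w$.

Now evaluate $k\,\cR(k,w)\chi$ using (\ref{curv}). The first term gives $(R(w,k)k)\cdot\chi=\gamma_{Aw}\chi$. The second gives $\dot Y_w\chi$. The third vanishes, since $k^2=0$ and $k\chi=0$. The last gives $(3\theta Y_w+Y_w\theta)\chi$. Thus
\begin{equation}\label{kR}
k\,\cR(k,w)\chi=X_w\chi\,,\qquad\chi\in S_k\,,
\end{equation}
with
\begin{equation}\label{X}
\boxed{X_w=\gamma_{Aw}+\gamma_w\dot\theta+3\dot\theta\gamma_w+\gamma_w\theta^2+6\theta\gamma_w\theta+9\theta^2\gamma_w\,.}
\end{equation}

\subsection{The Killing Vectors}

Let $W=S'\cap S_k$, so that $\dim W\ge N_s-16$. Take a Killing spinor $\epsilon$ whose value at our point is $\chi\in W$, and put $\xi=\kappa(\epsilon,\epsilon)$. By (\ref{Sig}), $\epsilon$ remains in $S_k$ along the geodesic and obeys $\dot\chi=\theta\chi$. Since $\theta$ is skew, $|\chi|$ is constant. Hence $\xi=|\chi|^2k$ along the geodesic, and $\nabla_k\xi=0$.

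It follows that $\nabla\xi$ is the sum of a rotation $G_\chi\in\mathfrak{so}(9)$ and a null rotation fixing $k$. For $w,w'\in\bR^9$, equations (\ref{pair}) and (\ref{Sig}) give
\begin{equation}\label{G}
\ip{G_\chi w}{w'}=-2\,\fB(\chi,w'\Sigma_w\chi)=\ip{\gamma_{w'}\chi}{Y_w\chi}\,.
\end{equation}
Define
\begin{equation}
J_\chi=\varrho(G_\chi)\in\spin(9)\,,\qquad K_\chi=|\chi|^2\theta-J_\chi\,.
\end{equation}
These are quadratic in $\chi$, and we denote their polarisations by $J(\chi,\eta)$ and $K(\chi,\eta)$.

The null rotation acts trivially on $S_k$ and on the components $F(k,e_a,e_b,e_c)$. So if $\epsilon'$ has value $\eta\in W$, then $\mathcal L_\xi\epsilon'$ has value $K_\chi\eta$. Likewise, $\mathcal L_\xi F=0$ gives $|\chi|^2\dot\theta=[J_\chi,\theta]$. Finally, $|\iota_kF|^2=144\|\theta\|^2/16$. Using (S1), (S3) and (\ref{kR}), we arrive at the following conditions.

\begin{prop}\label{conds}
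For all $\chi,\eta\in W$ and $w\in\bR^9$,
\begin{align}
X_wW&=0\,,\label{C1}\\
K(\chi,\eta)W&\subset W\,,\label{C2}\\
[J(\chi,\eta),\theta]&=\ip\chi\eta\,\dot\theta\,,\label{C3}\\
\tr A&=\tfrac92\|\theta\|^2\,.\label{C4}
\end{align}
\end{prop}

\section{Solving the Killing Spinor Equations}\label{sec:solve}

This section is purely algebraic, and $\dot\theta$ is treated simply as a second three-form. We assume the conditions of Proposition \ref{conds}, together with
\begin{equation}
n=\dim W\ge11\,,\qquad r=\dim W^\perp=16-n\le5\,.
\end{equation}
Our aim is to show that $X_w$ vanishes on all of $\Delta$.

Given a unit vector $v$, put $W_\pm(v)=W\cap\Delta_\pm(v)$. Each of these spaces has dimension at least $3$. We also decompose
\begin{equation}
\theta=\gamma_v\omega+q\,,\qquad \omega=\iota_v\theta\in\Lambda^2(v^\perp)\,,\qquad q\in\Lambda^3(v^\perp)\,.
\end{equation}
The two-form $\omega$ preserves $\Delta_\pm(v)$, whereas $q$ exchanges them. Statements about $W_-(v)$ follow from those about $W_+(v)$ on replacing $v$ by $-v$.

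\subsection{Constraints on the Flux and the Curvature}

\begin{lem}\label{m}
There is a constant $m\ge0$ such that, for all $\chi\in W$,
\begin{equation}\label{F1}
\boxed{|\theta\chi|=m|\chi|\,,\qquad\dot\theta\chi=2(\theta^2+m^2)\chi\,.}
\end{equation}
For every unit vector $v$ and unit spinor $\chi\in W_\pm(v)$,
\begin{equation}\label{F2}
\ip{Av}v=4m^2+12|\omega\chi|^2=16m^2-12|q\chi|^2\,.
\end{equation}
In particular, $4m^2\le A\le16m^2$ and $\|\theta\|^2\le32m^2$.
\end{lem}

\begin{proof}
From (\ref{X}) we find
\[
X_w-X_w^T=4(\gamma_wC-C^T\gamma_w)\,,\qquad C=\dot\theta-2\theta^2\,.
\]
By (\ref{C1}), this bilinear form vanishes on $W\times W$. Lemma \ref{tri} therefore gives $C\chi=\lambda\chi$ on $W$. Pairing with $\chi$ yields $\lambda|\chi|^2=2|\theta\chi|^2$, which proves (\ref{F1}) with $\lambda=2m^2$.

For a unit spinor $\chi\in W_+(v)$, we now have $|\omega\chi|^2+|q\chi|^2=m^2$ and
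\[
0=\ip\chi{X_v\chi}=\ip{Av}v-10m^2-6\left(|\omega\chi|^2-|q\chi|^2\right).
\]
This proves (\ref{F2}). The bound on $\|\theta\|$ follows from (\ref{C4}) and $\tr A\le144m^2$.
\end{proof}

If $m=0$, then $A=0$ and $\theta=0$. Also $\dot\theta=0$ by (\ref{C3}), and so $X_w=0$. \emph{From now on we assume that $m>0$.}

\begin{lem}\label{J}
Let $\chi\in W_+(v)$ be a unit spinor, and define $z\in v^\perp$ by $q\chi=\gamma_z\chi$. Then
\begin{equation}\label{Jform}
J_\chi=-3\omega+\sigma+\gamma_z\gamma_v\,,
\end{equation}
where $\sigma\in\spin(v^\perp)$ is the element which acts on $\Delta_+(v)$ as $4\,\omega\chi\wedge\chi$. Consequently $K_\chi\chi=0$, and for $\eta\in\Delta_+(v)$ orthogonal to $\chi$,
\begin{equation}\label{Kform}
K_\chi\eta=4\big(\omega\eta-\ip\chi{\omega\eta}\chi\big)+(q-\gamma_z)\eta\,.
\end{equation}
The first term of (\ref{Kform}) lies in $\Delta_+(v)$, and the second in $\Delta_-(v)$.
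\end{lem}

\begin{proof}
We have $Y_v\chi=4\omega\chi+2q\chi$, so (\ref{G}) gives $G_\chi v=2z$. Since $[\gamma_z\gamma_v,\gamma_v]=2\gamma_z$, this accounts for the last term of (\ref{Jform}).

For $w\perp v$, the component of $Y_w\chi$ in $\Delta_-(v)$ is
\[
\gamma_w\omega\chi-3\omega\gamma_w\chi=-3[\omega,\gamma_w]\chi-2\gamma_w\omega\chi\,.
\]
By (\ref{G}), the first term on the right contributes $-3\omega$ to $J_\chi$. The second contributes
\[
\sigma=\sum_{i<j}\ip{\gamma_{ij}\chi}{\omega\chi}\,\gamma_{ij}\,,
\]
where $i,j$ label an orthonormal basis of $v^\perp$. On $\Delta_+(v)$ the $\gamma_{ij}$ form an orthogonal basis of the skew matrices, each of squared norm $8$. Since $(\gamma_{ij},a\wedge b)=2\ip a{\gamma_{ij}b}$, we obtain $\sigma=4\,\omega\chi\wedge\chi$ there. The remaining assertions follow by substitution.
\end{proof}

\begin{lem}\label{top}
If $v$ is a unit vector with $\ip{Av}v=16m^2$, then $qW_\pm(v)=0$ and $\theta W_\pm(v)\subset W_\pm(v)$.
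\end{lem}

\begin{proof}
The first assertion follows from (\ref{F2}). Given $\eta\in W_+(v)$, choose a unit spinor $\chi\in W_+(v)$ orthogonal to it. Then $z=0$, so (\ref{Kform}) and (\ref{C2}) show that $\theta\eta=\omega\eta$ lies in $W$.
\end{proof}

Next we introduce
\begin{equation}
W_0=\{\chi\in W:\theta\chi\in W\}\,,\qquad W_1=W\cap W_0^\perp\,,\qquad \widehat W=W+\theta W\,.
\end{equation}
Put $s=\dim W_1$. This is the rank of the map $W\to\Delta/W$ induced by $\theta$, so
\begin{equation}\label{dims}
s\le r\,,\qquad\dim W_0=n-s\,,\qquad\dim\widehat W=n+s\,.
\end{equation}
For $\chi\in W_0$, equation (\ref{F1}) gives $|\theta^2\chi|=m^2|\chi|$ and $\ip\chi{\theta^2\chi}=-m^2|\chi|^2$. Equality thus holds in the Cauchy--Schwarz inequality, and we conclude that
\begin{equation}\label{W0}
\theta^2=-m^2\ \text{ on }W_0\,,\qquad\theta W_0=W_0\,,\qquad\dot\theta W_0=0\,.
\end{equation}
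In particular, $W_0$ has even dimension.

Suppose that $Av=\alpha v$, and that $\chi\in W_0\otimes\bC$ satisfies $\theta\chi=\pm im\chi$. Then (\ref{C1}) becomes
\begin{equation}\label{eig}
\big[\alpha+3\dot\theta+(3\theta\pm im)^2\big]\gamma_v\chi=0\,.
\end{equation}

\begin{lem}\label{two}
Suppose that $\dot\theta\widehat W=0$. Then $\bR^9=V_4\oplus V_{16}$, where $A=4m^2$ on $V_4$ and $A=16m^2$ on $V_{16}$. With $d=\dim V_{16}$,
\begin{equation}\label{trace}
\|\theta\|^2=\left(8+\tfrac83d\right)m^2\,.
\end{equation}
\end{lem}

\begin{proof}
By (\ref{F1}), $\theta^2=-m^2$ on $W$. Hence $\widehat W$ is $\theta$-invariant, and the eigenvalues of $(3\theta\pm im)^2$ on $\widehat W\otimes\bC$ are $-4m^2$ and $-16m^2$. The image of $\dot\theta$ is orthogonal to $\widehat W$.

If $A$ had a unit eigenvector $v$ with eigenvalue other than $4m^2$ or $16m^2$, then projecting (\ref{eig}) onto $\widehat W\otimes\bC$ would give $\gamma_vW_0\perp\widehat W$. This is impossible, because $\dim W_0+\dim\widehat W=2n>16$. Equation (\ref{trace}) now follows from (\ref{C4}).
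\end{proof}

\subsection{The Flux is Constant}\label{sec:const}

We now prove that $\dot\theta=0$. We begin by excluding a degenerate possibility.

\begin{lem}\label{deg}
There is no unit spinor $\eta\in W_1$ with $K_\eta W=0$.
\end{lem}

\begin{proof}
Suppose that $\eta$ is such a spinor. Choose $v$ with $\eta\in W_+(v)$, and write $K=K_\eta$. By (\ref{Kform}), $\omega$ maps $W_+(v)\cap\eta^\perp$ into $\bR\eta$. The former space has dimension at least $2$, so $\omega$ annihilates a unit spinor of $W_+(v)$. By (\ref{F2}), it then annihilates all of $W_+(v)$ and $W_-(v)$. Lemma \ref{J} gives
\begin{equation}
J_\eta=-3\omega+\gamma_z\gamma_v\,,\qquad|z|=m\,.
\end{equation}

Assume first that $\omega=0$. Then $J_\eta/m$ is an orthogonal matrix, and $J_\eta=\theta$ on $W$. Let $\nu_1,\dots,\nu_r$ be an orthonormal basis of $W^\perp$. Two-forms are orthogonal to three-forms, so
\[
0=(\theta,J_\eta)=nm^2+\sum_a\ip{\theta\nu_a}{J_\eta\nu_a}\,.
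\]
The Cauchy--Schwarz inequality and Lemma \ref{m} give
\[
n^2m^4\le rm^2\left(\|\theta\|^2-nm^2\right)\le(16-n)(32-n)\,m^4\,.
\]
This says that $48n\le512$, contrary to $n\ge11$.

Hence $\omega\ne0$. Its kernel in each of $\Delta_\pm(v)$ has even dimension at least $3$. By Lemma \ref{rank}, $\omega=x(\gamma_{12}+\gamma_{34})$ with $e_1,\dots,e_4$ orthogonal to $v$, and $\omega$ has rank $4$ on each of $\Delta_\pm(v)$. Put $Z=\ker\omega=\{\gamma_{1234}=1\}$, so that $\eta\in Z$. We will show that $Z\subset W_0$.

The skew matrix $K=\theta-J_\eta$ has image in $W^\perp$, so $\rk K\le4$. Its diagonal blocks on $\Delta_+(v)$ and $\Delta_-(v)$ are $4\omega$ and $2\omega$, and each has rank $4$. Therefore $\rk K=4$, and the projections of $\mathrm{im}\,K$ onto $\Delta_\pm(v)$ are exactly $\omega\Delta_\pm(v)$. It follows that $\mathrm{im}\,K\perp Z$, that is, $KZ=0$. Both $Z$ and $W$ thus lie in the twelve-dimensional space $\ker K$, and so $W\cap Z$ has codimension at most $1$ in $Z$.

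For $y\in\mathrm{span}(e_1,\dots,e_4)$, the two-form $\gamma_y\gamma_v$ exchanges $Z$ and $Z^\perp$. It is therefore orthogonal to $K$. It is also orthogonal to $\theta$, so
\[
0=(J_\eta,\gamma_y\gamma_v)=16\ip zy\,.
\]
Thus $z$ is orthogonal to $e_1,\dots,e_4$. Choose a unit vector $v'$ orthogonal to $e_1,\dots,e_4,v,z$. On $Z$ we have $\theta=\gamma_z\gamma_v$. Hence $\theta$ preserves the four-dimensional spaces $Z_\pm=Z\cap\Delta_\pm(v')$, and squares to $-m^2$ on them.

Each space $W\cap Z_\pm$ has dimension at least $3$. Applying (\ref{F2}) to $v'$ and a spinor in $W\cap Z_+$, we find that $\ip{Av'}{v'}=16m^2$. By Lemma \ref{top}, the spaces $W\cap Z_\pm$ are $\theta$-invariant, so they have even dimension. Hence $Z\subset W$. Since $\theta Z=Z$, we obtain $\eta\in Z\subset W_0$, which is a contradiction.
\end{proof}

Let $\fh\subset\spin(9)$ be the image under $J$ of the traceless symmetric tensors on $W$. Equivalently, $\fh$ is spanned by the $J(\chi,\eta)$ with $\chi,\eta\in W$ orthogonal. By (\ref{C2}) and (\ref{C3}), every $j\in\fh$ preserves $W$ and commutes with $\theta$. It therefore preserves $W_0$, $W_1$ and $W^\perp$, and (\ref{G}) gives
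\begin{equation}\label{equiv}
[j,J(\chi,\eta)]=J(j\chi,\eta)+J(\chi,j\eta)\,.
\end{equation}
Thus $\fh$ is a Lie algebra. For a unit spinor $\chi\in W$, we also find from (\ref{C3}) that
\begin{equation}\label{hdot}
[j,\dot\theta]=[[j,J_\chi],\theta]=2[J(j\chi,\chi),\theta]=0\,.
\end{equation}

For a unit spinor $\zeta\in W$ we have $K(\chi,\eta)-\ip\chi\eta K_\zeta\in\fh$ and $K_\zeta\zeta=0$. Hence $K(\chi,\eta)\zeta\in\fh\zeta$, so every $K(\chi,\eta)$ preserves $W_0$ and $W_1$. Polarising $K_\eta\eta=0$ gives
\begin{equation}\label{jac}
K_\eta\chi+2K(\eta,\chi)\eta=0\,,\qquad\chi,\eta\in W\,.
\end{equation}
If $\chi\in W_0$ and $\eta\in W_1$, the two terms lie in $W_0$ and $W_1$ respectively. Therefore
\begin{equation}\label{kill}
K_\eta W_0=0\qquad\text{for all }\eta\in W_1\,.
\end{equation}

\begin{prop}\label{static}
We have $\dot\theta=0$.
\end{prop}

\begin{proof}
There are two cases to consider.

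\medskip\noindent\textsc{Case 1:} $W_1\ne0$.

Let $\fh_1$ be the image under $J$ of the traceless symmetric tensors on $W_1$. It is an ideal of $\fh$ by (\ref{equiv}), and it annihilates $W_0$ by (\ref{kill}). For unit spinors $\eta,\eta'\in W_1$,
\begin{equation}\label{diff}
K_\eta\eta'=(K_\eta-K_{\eta'})\eta'\in\fh_1\eta'\,.
\end{equation}
If $\fh_1=0$, then (\ref{kill}) and (\ref{diff}) contradict Lemma \ref{deg}. So $\fh_1\ne0$.

A non-zero $j\in\fh_1$ is skew, annihilates $W_0$, and preserves the spaces $W_1$ and $W^\perp$, each of dimension at most $5$. Its rank is thus at most $4+4$. By Lemma \ref{rank}, it has rank exactly $4$ on each of these spaces, and its non-zero eigenvalues have equal modulus. In particular $s\in\{4,5\}$, and $\fh_1$ embeds in $\mathfrak{so}(W_1)$.

A two-dimensional abelian subalgebra of $\mathfrak{so}(4)$ or $\mathfrak{so}(5)$ is a Cartan subalgebra, and contains a matrix of rank $2$. So $\fh_1$ has no such subalgebra, and is isomorphic to $\mathfrak u(1)$ or $\mathfrak{su}(2)$.

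Suppose that $s=5$. The eigenvalues of $j$ on $W_1$ have the form $ic,ic,-ic,-ic,0$. For $\mathfrak{su}(2)$, these are the weights of two doublets and a singlet. For either algebra, then, the subspace of $W_1$ annihilated by $\fh_1$ is a line $\bR\eta$. Since $\fh_1$ is an ideal, $\fh$ preserves this line and hence annihilates it. For $\chi\in W$ orthogonal to $\eta$, equation (\ref{jac}) gives $K_\eta\chi=2J(\eta,\chi)\eta=0$. Thus $K_\eta W=0$, contrary to Lemma \ref{deg}.

Hence $s=4$. Since $r\ge s$ and $n-s$ is even, we have $n=12$ and $\dim W_0=8$. Suppose that $\fh_1=\bR j$, and fix a unit spinor $\eta\in W_1$. By (\ref{diff}), every non-zero element of $W_1$ is an eigenvector of $(j|_{W_1})^{-1}K_\eta$. So $K_\eta$ is a multiple of $j$ on $W_1$. The multiple is zero because $K_\eta\eta=0$, and this again contradicts Lemma \ref{deg}. Therefore $\fh_1\cong\mathfrak{su}(2)$.

Now $W_0$ is the kernel of any non-zero element of $\fh_1$. By Lemma \ref{rank}, there is a splitting $\bR^9=\bR^4\oplus\bR^5$ for which $W_0=\{\gamma_{1234}=1\}$. A skew matrix $a$ annihilating $W_0$ commutes with $\gamma_{1234}$, so
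\[
a\in\Lambda^2\bR^4\oplus(\bR^5\otimes\Lambda^2\bR^4)\oplus\Lambda^2\bR^5\oplus\Lambda^3\bR^5\,.
\]
It also obeys $a\gamma_{1234}=-a$. Multiplication by $\gamma_{1234}$ preserves the first two summands and exchanges the last two. Its $-1$ eigenspace in $\Lambda^2\bR^4$ is the space $\Lambda^2_+\cong\mathfrak{su}(2)$ of self-dual forms.

Hence a two-form annihilating $W_0$ lies in $\Lambda^2_+$, and a three-form annihilating $W_0$ lies in $\bR^5\otimes\Lambda^2_+$. This shows that $\fh_1=\Lambda^2_+$. By (\ref{W0}), it also shows that $\dot\theta$ lies in a sum of five adjoint representations of $\fh_1$. But $\dot\theta$ is $\fh_1$-invariant by (\ref{hdot}), so $\dot\theta=0$.

\medskip\noindent\textsc{Case 2:} $W_1=0$.

Here $W=W_0=\widehat W$, so $n\ge12$, $\dot\theta W=0$ and Lemma \ref{two} applies. Since $\|\theta\|^2\ge12m^2$, equation (\ref{trace}) gives $d\ge2$. Suppose that $\dot\theta\ne0$. Then $\ker\dot\theta=W$ by Lemma \ref{rank}.

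Take a unit vector $v\in V_{16}$ and a unit spinor $\chi\in W_+(v)$. By Lemma \ref{top}, we have $z=0$ and $\omega^2\chi=-m^2\chi$. Hence $\omega\chi\wedge\chi$ commutes with $\omega$. As $\spin(v^\perp)$ acts faithfully on $\Delta_+(v)$, the element $J_\chi=-3\omega+\sigma$ commutes with $\omega$. It also commutes with $\gamma_v$, and so
\begin{equation}\label{Jq}
\dot\theta=[J_\chi,q]\,.
\end{equation}
This anticommutes with $\gamma_v$. Therefore $\gamma_v$ preserves $\ker\dot\theta=W$, so that $W=W_+(v)\oplus W_-(v)$. Lemma \ref{top} now gives $qW=0$, or equivalently $\gamma_v\theta\gamma_v=\theta$ on $W$.

Let $e_1,\dots,e_d$ be an orthonormal basis of $V_{16}$. Apply to $\theta$ the commuting projections $a\mapsto\frac12(a+\gamma_ia\gamma_i)$ for $i=1,\dots,d$, and call the result $\theta_*$. By the last paragraph, $\theta_*=\theta$ on $W$. On the other hand, $\theta_*$ is the sum of those monomials in $\theta$ which contain all of $e_1,\dots,e_d$.

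It follows that $d\le3$ and $\theta_*=e_1\wedge e_2\wedge y$, with $y$ orthogonal to $e_1,e_2$ and $|y|=m$. Thus $\|\theta_*\|^2=16m^2$, while $\|\theta\|^2\le16m^2$ by (\ref{trace}). Hence $\theta=\theta_*$. For $v=e_1$ we then have $q=0$, and (\ref{Jq}) gives $\dot\theta=0$, a contradiction.
\end{proof}

\subsection{The Spectrum of the Flux}

\begin{thm}\label{alg}
If the conditions of Proposition \ref{conds} hold and $\dim W\ge11$, then $X_w=0$ on $\Delta$ for all $w\in\bR^9$.
\end{thm}

\begin{proof}
We may assume that $m>0$. By Proposition \ref{static}, Lemma \ref{two} applies. The space $\widehat W$ is $\theta$-invariant with $\theta^2=-m^2$, so it has even dimension. Its orthogonal complement has even dimension $r-s\le4$, and is a sum of at most two $\theta$-invariant planes.

Consider such a plane, on which $\theta$ has eigenvalues $\pm itm/3$ with $t\ge0$. Let $\nu\ne0$ be a real spinor in it. The existence of the plane means that $r-s\ge2$, and so
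\[
\dim W_0=16-r-s\ge18-2r\ge8\,.
\]
The nine-dimensional space $\{\gamma_w\nu:w\in\bR^9\}$ therefore cannot be orthogonal to $W_0$. Hence there are eigenvectors $v$ of $A$ and $\chi\in W_0\otimes\bC$ of $\theta$ such that $\gamma_v\chi$ has a non-zero component in the complexified plane. Equation (\ref{eig}) then gives $(t\pm1)^2\in\{4,16\}$ for one of the signs. Thus
\begin{equation}
t\in\{1,3,5\}\,.
\end{equation}

Let $t_1,t_2$ be the values for the two planes, with $t_a=3$ if a plane is absent. Then $\|\theta\|^2=12m^2+\frac29(t_1^2+t_2^2)m^2$. Comparison with (\ref{trace}) yields
\begin{equation}\label{dio}
\boxed{t_1^2+t_2^2=12d-18\,.}
\end{equation}
A sum of two integer squares is divisible by $3$ only if both integers are. Hence $t_1=t_2=3$ and $d=3$, and $\theta^2=-m^2$ on all of $\Delta$.

If $Av=\alpha v$, equation (\ref{X}) now reduces to
\[
X_v=(\alpha-10m^2)\gamma_v+6\theta\gamma_v\theta\,.
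\]
For $v\in V_4$ this equals $6(\gamma_v\theta+\theta\gamma_v)\theta=12(\iota_v\theta)\theta$. Since $\rk X_v\le5$ and $\theta$ is invertible, Lemma \ref{rank} gives $\iota_v\theta=0$, and so $X_v=0$. Therefore $\theta$ is a multiple of the volume form of $V_{16}$. For $v\in V_{16}$ it commutes with $\gamma_v$, so that $X_v=6m^2\gamma_v+6\theta^2\gamma_v=0$.
\end{proof}

\subsection{Summary of Results}

If $N_s\ge27$, then for every null vector $k$ there are an orthonormal basis of $\bR^9$ and a number $m\ge0$ for which the following hold.
\begin{center}
\begin{tabular}{|c|c|}\hline
Quantity & Solution\\ \hline\hline
$\theta$ & $m\,e_1\wedge e_2\wedge e_3$\\ \hline
$\dot\theta$ & $0$\\ \hline
$A$ & $m^2\,\mathrm{diag}(16,16,16,4,4,4,4,4,4)$\\ \hline
$X_w$ & $0$\\ \hline
\end{tabular}
\end{center}
These are the data of the Kowalski-Glikman wave, or of flat space if $m=0$.

It is instructive to compare this with the wave of \cite{Mi}. In terms of its mass parameter $\mu$, that solution has $n=10$, $m=\mu/4$ and $d=7$. The space $W^\perp$ consists of three planes, so (\ref{dio}) is replaced by $t_1^2+t_2^2+t_3^2=12d-9$. This has the solution $t_1=t_2=t_3=5$. Thus the divisibility argument fails exactly when the known example appears.

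\section{The Geometry of the Spacetime}\label{sec:geom}

We now show that $\cR=0$ at an arbitrary point of a background with $N_s\ge27$. Let $k$ be null and let $w\perp k$. The operator $k\,\cR(k,w)$ annihilates $S'$. By (\ref{kR}) and Theorem \ref{alg}, it also annihilates $S_k$.

Let $\mathcal N$ be the $\fB$-orthogonal complement of $S'$. This is the space of normal spinors of \cite{N31,N30}, and $\dim\mathcal N\le5$. As $S_k$ is Lagrangian, we have $S'+S_k=S$ unless $\mathcal N\cap S_k$ contains a spinor $\nu\ne0$. In that event $\kappa(\nu,\nu)$ is a non-zero multiple of $k$, by (\ref{pair}).

The exceptional null directions therefore lie in the smooth image of an open subset of the projective space of $\mathcal N$, which has dimension at most $4$. They have measure zero in the nine-dimensional sphere of null directions. By continuity, we obtain the operator identity
\begin{equation}\label{null}
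k\,\cR(k,w)=0\qquad\text{for all null $k$ and all $w\perp k$}\,.
\end{equation}

Let $U$ be the space of spinor-valued two-forms $u$ with $\Gamma^Nu_{MN}=0$. This is the irreducible $Spin(1,10)$-module of highest weight $(\frac32,\frac32,\frac12,\frac12,\frac12)$, the first summand in the standard decomposition
\[
\mathbf{55}\otimes\mathbf{32}=\mathbf{1408}\oplus\mathbf{320}\oplus\mathbf{32}\,.
\]
Let $U_0\subset U$ consist of those $u$ with $k\cdot u(k,w)=0$ for all null $k$ and all $w\perp k$. It is an invariant subspace.

To see that $U_0\ne U$, take a null frame as in section \ref{sec:kse} and a non-zero $\chi\in S_k$. Put
\[
u=(k\wedge e_1)\otimes\gamma_1\chi-(k\wedge e_2)\otimes\gamma_2\chi\,.
\]
Its gamma-trace vanishes, since $k\gamma_i\chi=0$ and $\gamma_1^2\chi=\gamma_2^2\chi$. However, $l\cdot u(l,e_1)=l\gamma_1\chi\ne0$. By irreducibility, $U_0=0$.

By (S2) and (\ref{null}), the two-form $\cR(\cdot,\cdot)\epsilon$ lies in $U_0$ for every $\epsilon\in S$. We conclude that
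\begin{equation}
\boxed{\cR=0\,.}
\end{equation}
Together with (S4), this proves the local part of Theorem \ref{main}. Appendix \ref{app:quot} shows that all $32$ local Killing spinors are globally defined, which completes the proof.

\section{Conclusions}

\subsection*{Summary}

We have shown that a $D=11$ background has either $N_s=32$ or $N_s\le26$, and the value $26$ is attained by the solution of \cite{Mi}. This completes the classification proposed in \cite{Gil} in the range $27\le N_s\le32$. It lowers the threshold of \cite{N30} from $30$ to the optimal value $27$, and it removes the hypotheses on the flux from the main theorem of \cite{BGS}.

The stabilisers of the Killing spinors play no part in the proof. The simplification comes from adapting the frame to one null direction, and then to one spinor at a time, while using the fact that the equations hold for every such choice.

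\subsection*{Outlook}

We have not classified the backgrounds with $N_s=26$. Proposition \ref{conds} holds for any $N_s$, and it would be natural to solve it for $\dim W=10$ in order to decide whether Michelson's wave is locally unique. This would require a replacement for Lemma \ref{tri}, whose proof needs three spinors of each chirality.

The reduction to null geodesics may also be useful in other supergravities. In type IIB the answer must differ, since a plane wave with $28$ supersymmetries exists there \cite{Mi}.

\appendix

\section{Proof of the Triality Lemma}\label{app:tri}

Here we prove Lemma \ref{tri}. Fix a unit vector $v$, and write $\Delta_\pm=\Delta_\pm(v)$ and $W_\pm=W\cap\Delta_\pm$. Then $\dim W_\pm\ge3$. For $\chi\in\Delta_+$, define a linear map
\[
T_\chi:\Delta_-\to v^\perp\,,\qquad\ip{T_\chi\eta}w=\ip{\gamma_w\chi}\eta\,.
\]
For unit $\chi$ this is an isometry between eight-dimensional spaces. Polarising, we find
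\[
T_\chi^TT_{\chi'}+T_{\chi'}^TT_\chi=2\ip\chi{\chi'}\,,\qquad T_\chi T_{\chi'}^T+T_{\chi'}T_\chi^T=2\ip\chi{\chi'}\,.
\]
These relations express triality: $\Delta_-\oplus v^\perp$ is a Clifford module for $\Delta_+$.

\medskip\noindent\textsc{Step 1:} \emph{$C$ maps $W_\pm$ into $\Delta_\pm$.}

Choose orthonormal spinors $\chi_1,\chi_2,\chi_3\in W_+$. Put $T_a=T_{\chi_a}$, and let $c_a$ be the component of $C\chi_a$ in $\Delta_-$. For $w\perp v$, condition (\ref{Csym}) reads $T_ac_b=T_bc_a$. Hence $c_2=T_1^TT_2c_1$ and $c_3=T_1^TT_3c_1$. The equation $T_2c_3=T_3c_2$ becomes
\[
T_2T_1^TT_3\,c_1=T_3T_1^TT_2\,c_1=-T_2T_1^TT_3\,c_1\,.
\]
So $c_1=0$. As $\chi_1$ was arbitrary, $CW_+\subset\Delta_+$. Replacing $v$ by $-v$ gives $CW_-\subset\Delta_-$.

\medskip\noindent\textsc{Step 2:} \emph{$C$ is a scalar on $W_+$.}

Take $\chi\in W_+$, $\eta\in W_-$ and $w\perp v$ in (\ref{Csym}). This gives $T_\chi C\eta=T_{C\chi}\eta$. For unit $\chi$ we thus have
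\[
C\eta=T_\chi^TT_{C\chi}\eta\,,\qquad\ip\eta{C\eta}=\ip\chi{C\chi}|\eta|^2\,.
\]
It follows that $\ip\chi{C\chi}$ takes a constant value $\lambda$ on the unit sphere of $W_+$. By (\ref{Csym}) with $w=v$, the form $\ip\chi{C\chi'}$ is symmetric on $W_+$. Hence $D=C-\lambda$ maps $W_+$ into $\Delta_+\cap W_+^\perp$, and
\begin{equation}\label{Deq}
D\eta=T_\chi^TT_{D\chi}\eta\qquad\text{for all unit }\chi\in W_+\text{ and all }\eta\in W_-\,.
\end{equation}
Taking norms, we see that $|D\chi|=\tau|\chi|$ on $W_+$ for a constant $\tau$.

Suppose that $\tau\ne0$. Then the six spinors $\chi_a$ and $\zeta_a=D\chi_a/\tau$ are orthonormal in $\Delta_+$. The operators $I_a=T_{\chi_a}^TT_{\zeta_a}$ are commuting complex structures on $\Delta_-$, and they agree on $W_-$ by (\ref{Deq}). So $W_-$ lies in the image of the projection
\[
\tfrac14(1-I_1I_2)(1-I_1I_3)=\tfrac14(1-I_1I_2-I_1I_3-I_2I_3)\,.
\]
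For $a\ne b$, the operator $I_aI_b$ is a product of four distinct Clifford generators. It is traceless on $\Delta_-$, because it anticommutes with the product of one of these generators and a fifth. The projection therefore has rank $2$, contradicting $\dim W_-\ge3$. Hence $\tau=0$, and $C=\lambda$ on $W_+$.

\medskip
Every spinor of $W$ lies in $W_+(v)$ for some $v$. So every non-zero element of $W$ is an eigenvector of $C$, and $C$ is a scalar. \qed

\section{Discrete Quotients}\label{app:quot}

We show that $N_s\ge27$ implies $N_s=32$. The strategy is the one used for $N_s=31$ and $30$ in \cite{FG,N30}.

By section \ref{sec:geom}, the background is locally isomorphic to a simply-connected maximally supersymmetric symmetric space $M_0$. Local isometries of $M_0$ extend globally, so the universal cover of $M$ has a developing map into $M_0$. This identifies their $32$-dimensional spaces of Killing spinors. A deck transformation acts on this space as a spin lift $\phi$ of an isometry of $M_0$ which preserves $F$, the orientation and the time orientation.

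The Killing spinors of $M$ are those fixed by all such $\phi$. It therefore suffices to prove that
\[
\rk(\phi-1)\le5\quad\Longrightarrow\quad\phi=1\,.
\]
We use the following observation. If $a$ is not a scalar and $b$ acts on $\bC^p$, then
\begin{equation}\label{tens}
\rk(a\otimes b-1)\ge p\,.
\end{equation}
Indeed, if $ae\notin\bC e$, then $a\otimes b-1$ is injective on $e\otimes\bC^p$.

\medskip\noindent\textsc{Case 1:} \emph{Minkowski space.}

Here $\phi\in Spin(1,10)$. The vectors $\kappa(\epsilon,\epsilon')$ formed from any subspace of $S$ of dimension greater than $16$ span $\bR^{1,10}$ \cite{FH}. So $\phi$ fixes every vector, and $\phi=\pm1$. Since it fixes a non-zero spinor, $\phi=1$.

\medskip\noindent\textsc{Case 2:} \emph{$AdS_4\times S^7$ and $AdS_7\times S^4$.}

The flux is a multiple of the volume form of the four-dimensional factor. The isometry thus preserves the orientations of both factors and the time orientation, and so it lies in the identity component. The complexified Killing spinors form the module $\bC^4\otimes\bC^8$, on which $\phi=a\otimes b$ with $a\in Sp(4,\bC)$ and $b\in SO(8,\bC)$.

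By (\ref{tens}) we have $a=\pm1$, and we absorb the sign into $b$. Then $4\rk(b-1)\le5$. An orthogonal transformation with $\rk(b-1)=1$ is a reflection and has determinant $-1$. Hence $b=1$.

\medskip\noindent\textsc{Case 3:} \emph{The Kowalski-Glikman wave.}

The isometries are generated by a Heisenberg group, translations in the light-cone time $x^+$, the group $O(3)\times O(6)$, and the reflection $x^\pm\to-x^\pm$. Preserving the time orientation, $F$ and the orientation removes the reflection and reduces $O(3)\times O(6)$ to $SO(3)\times SO(6)$.

Evaluate the Killing spinors at a point of the central null geodesic, along which $\theta=m\gamma_{123}$ with $m>0$. Describe a spinor $\epsilon\in S_k\oplus S_l$ by its component $\chi\in S_k$ and by $\psi=k\epsilon$. The action of the symmetries \cite{FP2}, which can also be read off from (\ref{Sig}), is
\[
\phi(\chi,\psi)=\Big(e^{t\theta}h\chi\,,\ e^{-3t\theta}h\big(\psi+(\gamma_p+\gamma_y\theta)\chi\big)\Big)\,.
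\]
Here $t\in\bR$ and $h\in Spin(3)\times Spin(6)$, while $p,y\in\bR^9$ parametrise the Heisenberg group modulo its centre.

With the complex structure $\theta/m$, we have $\Delta=\bC^2\otimes\bC^4$ and $h=a\otimes b$, where $a\in SU(2)$ and $b\in SU(4)$. Each diagonal block of $\phi-1$ has complex rank at most $2$. By (\ref{tens}) we have $a=\pm1$, and we again absorb the sign into $b$. Then $e^{imt}b$ and $e^{-3imt}b$ each fix a subspace of $\bC^4$ of dimension at least $3$. They have a common fixed vector, so $e^{4imt}=1$. The two matrices are thus equal and have determinant $1$, and so they are the identity.

It remains to consider $\gamma_p+\gamma_y\theta$, which has rank at most $5$. If exactly one of $p,y$ were non-zero, it would be invertible. If both were non-zero, then $\gamma_p\gamma_y\theta$ would have the eigenvalue $-|p|^2$ with multiplicity at least $11$. This is impossible for a traceless multiple of an orthogonal $16\times16$ matrix. Hence $p=y=0$ and $\phi=1$. \qed

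\begin{thebibliography}{99}

\bibitem{BFP} M. Blau, J. Figueroa-O'Farrill and G. Papadopoulos, \emph{Penrose limits, supergravity and brane dynamics}, hep-th/0202111.

\bibitem{BMO} M. Blau, P. Meessen and M. O'Loughlin, \emph{G\"odel, Penrose, anti-Mach: extra supersymmetries of time-dependent plane waves}, hep-th/0306161.

\bibitem{CLP} M. Cveti\v{c}, H. L\"u and C. N. Pope, \emph{M-theory pp-waves, Penrose limits and supernumerary supersymmetries}, hep-th/0203229.

\bibitem{BGS} E. Di Bella, W. A. de Graaf and A. Santi, \emph{Some rigidity results for supergravity backgrounds in 11 dimensions}, arXiv:2603.19923.

\bibitem{FG} J. Figueroa-O'Farrill and S. Gadhia, \emph{M-theory preons cannot arise by quotients}, hep-th/0702055.

\bibitem{FH} J. Figueroa-O'Farrill and N. Hustler, \emph{The homogeneity theorem for supergravity backgrounds}, arXiv:1208.0553.

\bibitem{FMP} J. Figueroa-O'Farrill, P. Meessen and S. Philip, \emph{Supersymmetry and homogeneity of M-theory backgrounds}, hep-th/0409170.

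\bibitem{FP2} J. Figueroa-O'Farrill and G. Papadopoulos, \emph{Homogeneous fluxes, branes and a maximally supersymmetric solution of M-theory}, hep-th/0105308.

\bibitem{FP} J. Figueroa-O'Farrill and G. Papadopoulos, \emph{Maximally supersymmetric solutions of ten- and eleven-dimensional supergravities}, hep-th/0211089.

\bibitem{FS} J. Figueroa-O'Farrill and A. Santi, \emph{On the algebraic structure of Killing superalgebras}, arXiv:1608.05915.

\bibitem{GH} J. P. Gauntlett and C. M. Hull, \emph{pp-waves in 11-dimensions with extra supersymmetry}, hep-th/0203255.

\bibitem{GP} J. P. Gauntlett and S. Pakis, \emph{The geometry of $D=11$ Killing spinors}, hep-th/0212008.

\bibitem{Gil} J. J. Gillard, \emph{Spinorial Geometry and Supergravity}, Ph.D. thesis, King's College London, hep-th/0608139.

\bibitem{GGP04} J. Gillard, U. Gran and G. Papadopoulos, \emph{The spinorial geometry of supersymmetric backgrounds}, hep-th/0410155.

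\bibitem{N30} U. Gran, J. Gutowski and G. Papadopoulos, \emph{M-theory backgrounds with 30 Killing spinors are maximally supersymmetric}, arXiv:1001.1103.

\bibitem{N31} U. Gran, J. Gutowski, G. Papadopoulos and D. Roest, \emph{$N=31$, $D=11$}, hep-th/0610331.

\bibitem{Ha} F. R. Harvey, \emph{Spinors and Calibrations}, Academic Press, 1990.

\bibitem{Mi} J. Michelson, \emph{A pp-wave with 26 supercharges}, hep-th/0206204.

\bibitem{Sa} A. Santi, \emph{Remarks on highly supersymmetric backgrounds of 11-dimensional supergravity}, arXiv:1912.10688.

\end{thebibliography}

\end{document}
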